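\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\sq}{\mathsf S}
\newcommand{\rc}{\mathsf R}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Discontinuous demixing in the multicomponent\\ Widom--Rowlinson model on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the Widom--Rowlinson model on $\Z^2$, in which $M$ types of particles share a fugacity $\lambda$ and unlike particles cannot be adjacent. Simulations by Lebowitz, Mazel, Nielaba and \v{S}amaj indicated in 1995 that its demixing transition is discontinuous as soon as $M\ge5$. This was known only for large $M$, and we prove it for every $M\ge5$: at the demixing threshold the order parameter jumps, and $M$ demixed Gibbs measures coexist with a mixed one whose connectivity decays exponentially. The reason is that, at every fugacity, the interfaces between occupied and empty sites have exponential tails. It also follows that the Metropolis dynamics on an even $L\times L$ torus has tunneling and mixing times $e^{\Theta(L)}$ at every fixed fugacity without a mixed phase. The proof labels the clusters by vertices of the tree associated with the free product $\Z_{M-2}*\Z_2$, which is transient exactly when $M\ge5$.
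\end{abstract}

\section{Introduction}
\label{sec1}
Widom and Rowlinson~\cite{WR70} proposed a mixture of two species, interacting only through the exclusion of unlike particles, as a model for condensation. Lebowitz and Gallavotti~\cite{LG71} studied its lattice version, and Runnels and Lebowitz~\cite{RL74} extended it to $M$ species. At small fugacity $\lambda$ the species are mixed, whereas at large fugacity the system \textit{demixes} and one species prevails.

The phase diagram on $\Z^2$ was explored by Lebowitz, Mazel, Nielaba and \v{S}amaj~\cite{LMNS95}. Their simulations indicate that demixing is continuous for $M\le4$ and discontinuous for $M\ge5$, and that for $M\ge7$ it is preceded by a crystal phase, in which the species are still mixed but one sublattice is preferred. Discontinuity has been proved when $M$ is large enough, by Pirogov--Sinai theory~\cite{LMNS95} and, by Georgii and Zagrebnov~\cite{GZ01}, with chessboard estimates. Both methods use $1/M$ as a small parameter.

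The threshold $M=5$ is that of the planar Potts model, for which discontinuity was proved by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion~\cite{DGHMT21}, and again by Ray and Spinka~\cite{RS20}. These proofs work at the self-dual point and use the FKG inequality and an exact mapping to the six-vertex model. For the Widom--Rowlinson model no self-duality or exact solution is known, and the occupied sites violate the FKG lattice condition. On general graphs even the occurrence of demixing is not monotone in $\lambda$~\cite{BHW99}.

The Metropolis dynamics of the model was analyzed by Zocca~\cite{Z18}, who found the asymptotics of the tunneling and mixing times on a fixed square lattice as $\lambda\to\infty$. In that limit these times are governed by the cheapest layer of empty sites that separates two species. At fixed $\lambda$ and in large volumes, energy must be replaced by free energy, and one needs to know whether long interfaces remain unlikely all the way down to the transition.

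In this paper we show that for $M\ge5$ long interfaces are exponentially unlikely at \textit{every} fugacity. This gives both the discontinuity of the transition and the order of the tunneling time. The idea is to split the $M$ colors into classes of sizes $M-2$ and $2$ and to take a Fourier transform in each class. By planarity, the clusters then carry labels in a tree, and the labels of nested clusters perform a random walk on it. For $M\ge5$ the tree has a non-constant bounded harmonic function $\varphi$. Local averages of $\varphi$ therefore settle near a countable set and can be rounded. A transfer matrix estimate shows that it is very costly for the rounded average to vary in space, while long interfaces can be used to build vortices, around which it has to vary on every scale.

Several ingredients have earlier sources. The sum over scales is modeled on the argument of McBryan and Spencer~\cite{MS77}, and our transfer matrix estimate is a nonlinear substitute for Gaussian domination~\cite{FSS76}. Tree-valued height functions are known for loop models~\cite{PS19}, and free products of cyclic groups arise from the same partial Fourier transform in the theory of quantum permutation groups~\cite{W98,B20}. Section~\ref{sec4} uses the incompatibility of order and disorder variables, as in~\cite{KC71,L20}. The result is analogous to the recently proved exponential decay for planar $O(n)$ spins with $n\ge3$~\cite{OAI26,DHY26}, which we do not use.

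\section{Model description and main results}
\label{sec2}
A \textit{Widom--Rowlinson (WR) configuration} on a graph assigns to each site $z$ a value $\sigma(z)\in\{0,1,\dots,M\}$, in such a way that adjacent sites never carry two different nonzero values. The site is \textit{empty} if $\sigma(z)=0$, and otherwise \textit{occupied} by a particle of \textit{color} $\sigma(z)$. We write $\eta(z)=\one_{\{\sigma(z)\neq0\}}$ and denote the number of particles by $|\sigma|$. On a finite graph, $\sigma$ has probability proportional to $\lambda^{|\sigma|}$. We call this measure $\mu_L$ on the $L\times L$ torus, and $\mu_\Lambda$ on a rectangle $\Lambda\subset\Z^2$, with partition function $Z_\Lambda$. The sites outside $\Lambda$ are regarded as empty. Distances are measured in the maximum norm.

Let $\cG(\lambda)$ be the set of translation-invariant Gibbs measures on $\Z^2$. It contains the weak limits of $\mu_L$. We call $\nu\in\cG(\lambda)$ \textit{demixed} if almost surely there is an infinite connected set of occupied sites, necessarily of one color, and \textit{mixed} if almost surely there is none. Define
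\[
\cD:=\{\lambda>0:\cG(\lambda)\text{ contains a demixed measure}\},\qquad
\cU:=\{\lambda>0:\cG(\lambda)\text{ contains a mixed measure}\},
\]
and the \textit{order parameter}
\[
\mathfrak m(\lambda):=\max_{\nu\in\cG(\lambda)}\big[\nu(\sigma(0)=1)-\nu(\sigma(0)=2)\big].
\]

\begin{thm}[Discontinuity of the demixing transition]\label{thm:main}
Let $M\ge5$. For every compact interval $I\subset(0,\infty)$ there are $c,C>0$ such that the following statements hold.
\begin{itemize}
\item[\textup{(i)}] $\cD$ and $\cU$ are closed in $(0,\infty)$ and cover it. Moreover, $\cD$ is bounded away from $0$ and $\cU$ is bounded.
\item[\textup{(ii)}] $\mathfrak m(\lambda)=0$ for $\lambda\notin\cD$, and $\mathfrak m(\lambda)\ge c$ for $\lambda\in\cD\cap I$.
\item[\textup{(iii)}] If $\lambda\in I$ and $\nu\in\cG(\lambda)$ is mixed, then $\nu(0\text{ and }z\text{ are joined by occupied sites})\le Ce^{-c|z|}$.
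\item[\textup{(iv)}] At $\lambda_{\mathrm d}:=\min\cD$ the order parameter jumps from $0$ to a positive value. The set $\cG(\lambda_{\mathrm d})$ contains $M+1$ mutually singular measures, a demixed one for each color and a mixed one.
\end{itemize}
\end{thm}

We now turn to the dynamics. The \textit{Metropolis chain} on the torus moves from $\sigma$ to a WR configuration $\sigma'$, obtained by adding or removing one particle, with probability $(ML^2)^{-1}\min\{1,\lambda^{|\sigma'|-|\sigma|}\}$. Let $t^{\mathrm{mix}}_L$ be its total variation mixing time at level $1/4$. At fixed $\lambda$, the fully occupied configurations considered in~\cite{Z18} have to be replaced by phases, which we describe through interfaces.

An \textit{occupied cluster} is a nearest-neighbor component of occupied sites. An \textit{empty cluster} is a component of empty sites, where diagonal steps are allowed as well. The dual edges that separate an occupied site from an empty one form curves, which we call \textit{interfaces}. Where four such edges meet, the curves turn around the two occupied sites. Thus an interface is accompanied, within distance $1/2$, by an occupied path on one side and by an empty path on the other. On the torus we measure the diameter of an interface on its lift to the plane. If all interfaces have diameter less than $L/10$, exactly one cluster is surrounded by no interface. For $i=0,\dots,M$, let $\cS_i$ be the set of such configurations in which this cluster has the value $i$.

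\begin{thm}[Tunneling and mixing times at fixed fugacity]\label{thm:dyn}
Let $M\ge5$ and $\lambda\notin\cU$, and let $i\ne j$ be two colors. Let $\tau$ be the hitting time of $\cS_j$ for the chain started from $\mu_L(\,\cdot\mid\cS_i)$. There are $c,C>0$ such that, as $L\to\infty$ along even integers,
\[
\mu_L(\cS_i)\to\frac1M,\qquad \mathbb P\big(e^{cL}\le\tau\le e^{CL}\big)\to1,\qquad e^{cL}\le t^{\mathrm{mix}}_L\le e^{CL}.
\]
\end{thm}

Theorem~\ref{thm:dyn} covers all $\lambda>\max\cU$, and by Theorem~\ref{thm:main}(i) this endpoint is itself a point of coexistence. One expects that $\max\cU=\lambda_{\mathrm d}$ and that the total particle density jumps there too. We prove neither of these two statements, and we do not address continuity for $M\le4$.

From now on $M\ge5$ and $I$ are fixed and $\lambda\in I$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $M$ and $I$, and all estimates are uniform in $\lambda\in I$.

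\section{Analysis of the interfaces}
\label{sec3}
In this section we derive the main results from the following structural property of the model, which we in turn reduce to one estimate, Proposition~\ref{prop:pinned}.

\begin{thm}[Exponential tails for interfaces]\label{thm:tails}
Under every $\nu\in\cG(\lambda)$, a given dual edge belongs to an interface of diameter at least $n$ with probability at most $Ce^{-cn}$. The same holds under $\mu_L$ when $L$ is even and $n\le L$.
\end{thm}

We begin with two general tools.

\begin{lem}[Change of boundary conditions]\label{lem:bc}
Let $\Lambda$ be a rectangle with sides at most $\ell$. Let $\mu$ satisfy the Gibbs equations on $\Lambda$ and on the layer of sites around it. Then $e^{-C\ell}\mu_\Lambda(F)\le\mu(F)\le e^{C\ell}\mu_\Lambda(F)$ for every event $F$ in $\Lambda$.
\end{lem}
\begin{proof}
Let $F_0$ be the event that the layer is empty. Then $\mu(F\cap F_0)=\mu(F_0)\mu_\Lambda(F)$. Removing the particles from the layer shows that $\mu(F\cap F_0)\ge e^{-C\ell}\mu(F)$, and in particular $\mu(F_0)\ge e^{-C\ell}$.
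\end{proof}

Let $E$ be an event in the \textit{block} $[0,\ell_1]\times[0,\ell_2]$. Repeated reflections in the sides tile the plane by blocks and produce a \textit{copy} of $E$ in each of them. Let $E^N$ be the intersection of the $N^2$ copies in $\Lambda_N:=[0,N\ell_1]\times[0,N\ell_2]$, and put
\[
\zeta(E):=\limsup_{N\to\infty,\ N\in4\Z}\ \mu_{\Lambda_N}(E^N)^{1/N^2}.
\]
On a torus with even sides, a nearest-neighbor model is reflection positive with respect to lines of sites. We use two standard consequences~\cite{FILS78,B09}. First, if $F$ is an event in one half of the torus and $F'$ is its mirror image, then $\mu(F)^2\le\mu(F\cap F')$. Second, on the $N\ell_1\times N\ell_2$ torus with $N$ even, the \textit{chessboard estimate} bounds the probability of the copies of $E$ in $m$ distinct blocks by $\zeta_N^m$, where $\zeta_N^{N^2}$ is the probability of all $N^2$ copies.

\begin{lem}[Chessboard bounds]\label{lem:chess}
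Let $F$ be the intersection of the copies of $E$ in $m$ distinct blocks. Then $\nu(F)\le\zeta(E)^m$ for every $\nu\in\cG(\lambda)$. If $L$ is even and the blocks lie in a square of side $n\le L/4$, then $\mu_L(F)\le e^{Cn^2/L}\zeta(E)^m$.
\end{lem}
\begin{proof}
Lemma~\ref{lem:bc}, applied in $\Lambda_{N-4}$, gives $\limsup\zeta_N\le\zeta(E)$ along multiples of $4$. Place in $\Lambda_{N-4}$ translates $F_1,\dots,F_k$ of $F$ by vectors of $2\ell_1\Z\times2\ell_2\Z$ that use distinct blocks, with $k$ of order $N^2$. For $y>0$, the chessboard estimate bounds the torus expectation of $\prod_j(1+y\one_{F_j})$ by $(1+y\zeta_N^m)^k$. Lemma~\ref{lem:bc} and Jensen's inequality yield
\[
k\,\nu(F)\log(1+y)\le k\log(1+y\zeta_N^m)+O(N).
\]
Letting $N\to\infty$ and then $y\to0$ proves the first bound.

For the second, let $j$ satisfy $2^jn\le L/4<2^{j+1}n$. Starting from the smallest rectangle that contains the blocks, double the event by reflection $j$ times in each direction. The resulting event $F^*$ consists of $4^jm$ copies of $E$. Comparing with any $\nu\in\cG(\lambda)$ we get
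\[
\mu_L(F)^{4^j}\le\mu_L(F^*)\le e^{CL}\nu(F^*)\le e^{CL}\zeta(E)^{4^jm},
\]
and the claim follows from $4^j\ge(L/8n)^2$.
\end{proof}

Take the block $[0,r]\times[0,3r]$ and integers $0\le x\le r/2$ and $1\le y,y'\le3r$. The \textit{pinned crossing} $E(x,y,y')$ is the event that the block contains an arc of an interface with the following properties: it runs from $(0,y-\frac12)$ to $(r,y'-\frac12)$, meets the vertical sides only at its ends, has its occupied side above, and passes through $(x,\frac12)$.

\begin{prop}[Pinned crossings are rare]\label{prop:pinned}
If $r$ is large enough, every pinned crossing $E$ satisfies $\zeta(E)\le r^{-13}$.
\end{prop}

This is proved in Sections~\ref{sec4}--\ref{sec6}. We first show that it implies the three theorems.

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
Follow a long interface from one of its dual vertices $p$ until it first reaches distance $r+\frac12$. The last part of this arc crosses a strip of width $r$ bounded by lines of sites, and has extent at most $2r$ along the strip. Rotate and reflect it so that the strip is vertical and the occupied side is above. Translate it so that its lowest point has height $\frac12$, and reflect it horizontally if necessary. We obtain a pinned crossing. Hence the image of a pinned crossing under a lattice symmetry occurs in a block within distance $4r+1$ of $p$. Classify these images by their shape and by their position modulo the periods $2r$ and $6r$ of their tiling. There are $K\le Cr^5$ classes, and the members of a class are copies of one event.

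Let $m:=\lfloor n/(20rK)\rfloor$, which we may assume positive. An interface as in the theorem contains an arc from an endpoint $p_1$ of the given edge to a point at distance at least $n/2$. Let $p_{i+1}$ be the last vertex of this arc within distance $10r$ of $p_i$. The points $p_1,\dots,p_{Km}$ are at mutual distances at least $10r$, so their blocks are distinct, and $m$ of them belong to one class. The successive displacements from $p_1$ to these $m$ blocks have total length at most $20rKm$, which leaves at most $(CrK)^{2m}$ possible positions. By Lemma~\ref{lem:chess} and Proposition~\ref{prop:pinned}, the probability under $\nu$ is at most $K(Cr^{12}r^{-13})^m$. We fix $r$ so large that this is at most $Ke^{-m}$.

On the torus there is an additional factor $e^{Cn^2/L}$. It is harmless when $n\le\epsilon L$ for a small $\epsilon>0$, and the range $\epsilon L\le n\le L$ follows by monotonicity in $n$.
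\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\nu\in\cG(\lambda)$. By Theorem~\ref{thm:tails}, all interfaces are finite and
\begin{equation}\label{eq:surround}
\nu(\text{an interface of diameter at least }n\text{ surrounds }0)\le Ce^{-cn}.
\end{equation}
Thus every site is surrounded by finitely many interfaces, and the sites surrounded by none form the unique infinite cluster, which is either occupied or empty. Statement (iii) follows from~\eqref{eq:surround}, applied to the outer interface of the cluster of $0$.

Let $p(\nu)$ be the probability that the infinite cluster is occupied. Let $\chi_n\in\{0,1\}$ be the sum modulo $2$ of $\eta(0)$ and the number of interfaces of diameter less than $n$ that surround $0$. This is a local function, and $|p(\nu)-\nu(\chi_n)|\le Ce^{-cn}$. Hence $p$ is continuous on the compact set $\{(\lambda,\nu):\lambda\in I,\ \nu\in\cG(\lambda)\}$. It follows that $\cD$ and $\cU$, the projections of $\{p=1\}$ and $\{p=0\}$, are closed. They cover $(0,\infty)$ because conditioning on a translation-invariant tail event, such as the value of the infinite cluster, preserves $\cG(\lambda)$.

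The occupied sites are dominated by independent percolation with density $M\lambda/(1+M\lambda)$, so $\cD$ contains no small $\lambda$. For $\lambda\ge1$, the event $\{\sigma(0)=0\}$ in the unit block has $\zeta\le(M+1)\lambda^{-1/4}$. Among any $n$ sites at least $n/4$ lie in one coset of $2\Z^2$. By Lemma~\ref{lem:chess}, if $\zeta\le1$, an empty path of $n$ sites starts at $0$ with probability at most $8^n\zeta^{n/4}$. So $\cU$ contains no large $\lambda$, and (i) is proved.

Given $\eta$, the finite occupied clusters have independent uniform colors, so $\mathfrak m=0$ outside $\cD$. If $\lambda\in\cD$, conditioning and permuting the colors gives, for each color, a measure in $\cG(\lambda)$ whose infinite cluster has that color. By~\eqref{eq:surround} this cluster comes within a fixed distance of $0$ with probability at least $\frac12$, so its density is at least $c$. This proves (ii). Finally, $(0,\lambda_{\mathrm d})\subset\cU$ and $\cU$ is closed, so $\lambda_{\mathrm d}\in\cD\cap\cU$, which gives (iv).
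\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $\mathcal B$ be the complement of $\cS_0\cup\dots\cup\cS_M$. By Theorem~\ref{thm:tails}, $\mu_L(\mathcal B)\le Ce^{-cL}$, and $\mu_L(\cS_0)\le1-\mu_L(\chi_n)+Ce^{-cn}$ for $n<L/10$. Since $\lambda\notin\cU$, all weak limits of $\mu_L$ are demixed. Hence $\mu_L(\cS_0)\to0$, and $\mu_L(\cS_i)\to1/M$ by symmetry.

A configuration in $\cS_i$ has a horizontal and a vertical winding cycle of color $i$ that avoid any prescribed site: take lines far from the site and make detours around the outermost interfaces. These cycles survive the update of that site and prevent any other cluster from winding around the torus. So the chain can leave $\cS_i$ only through $\mathcal B$. By stationarity, it does so within $t$ steps with probability at most $t\mu_L(\mathcal B)/\mu_L(\cS_i)$. This proves both lower bounds.

For the upper bounds we use canonical paths~\cite{S92}. Given $\sigma,\sigma'$ and $1\le t\le L$, let $\sigma^t$ be empty on rows $0$ and $t$, equal to $\sigma'$ between them, and equal to $\sigma$ elsewhere. Go from $\sigma$ to $\sigma'$ through $\sigma^1,\dots,\sigma^L$, each time emptying row $t+1$ before filling row $t$. Let $\xi$ be visited at stage $t$, and define $\bar\sigma^t$ like $\sigma^t$ with $\sigma$ and $\sigma'$ exchanged. Then $(t,\xi,\bar\sigma^t)$ determines $(\sigma,\sigma')$ up to $O(L)$ sites, and $\mu_L(\sigma)\mu_L(\sigma')\le e^{CL}\mu_L(\xi)\mu_L(\bar\sigma^t)$. The congestion, and hence the mixing time, is at most $e^{CL}$. The bound on $\tau$ follows because $\mu_L(\cS_j)\to1/M$.
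\end{proof}

\section{Geometrical features of WR configurations in infinite volume}
\label{sec4}
In this section we show that long interfaces have small density, even after conditioning on a moderately unlikely event. The main point is to exclude an infinite interface, which finite energy alone does not do~\cite{HM09}.

Let $\Lambda$ be a rectangle with $h$ rows and sides at most $\ell$. Put $W(i,j)=0$ if $i$ and $j$ are different colors, and $W(i,j)=1$ otherwise. The \textit{transfer matrix} is the symmetric matrix
\[
T(\xi,\xi'):=\lambda^{(|\xi|+|\xi'|)/2}\prod_xW(\xi(x),\xi'(x)),
\]
indexed by the WR configurations of one row. Operator norms refer to the Euclidean norm. If $\varnothing$ is the empty row, then $Z_\Lambda=T^{h+1}(\varnothing,\varnothing)$. Bounding the norm of $T^{h+1}$ by the sum of its entries gives
\begin{equation}\label{eq:norm}
\|T\|^{h+1}\le e^{C\ell}Z_\Lambda .
\end{equation}

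A real matrix $O$ is \textit{local} on $[p,q]$ if $O(\xi,\xi')$ vanishes unless $\xi=\xi'$ outside $(p,q)$, and otherwise depends only on the restrictions of $\xi,\xi'$ to $[p,q]$. Local operators are closed under sums, products and transposition, and those on disjoint intervals commute. Writing $\sigma_t$ for row $t$ of $\sigma$, define
\[
\widehat O(\sigma):=\frac{\sum_{\xi,\xi'}T(\sigma_1,\xi)O(\xi,\xi')T(\xi',\sigma_{-1})}{\sum_\xi T(\sigma_1,\xi)T(\xi,\sigma_{-1})},
\]
where $\xi$ and $\xi'$ agree with $\sigma_0$ outside $(p,q)$. After canceling common factors, this is a local function of $\sigma$. For $\nu\in\cG(\lambda)$ put $\langle O\rangle:=\nu(\widehat O)$. Enlarging $[p,q]$ replaces $\widehat O$ by a conditional expectation, so $\langle O\rangle$ is well defined and linear. If $O$ is multiplication by a function $f$, then $\langle O\rangle=\nu(f)$.

\begin{lem}[Positivity]\label{lem:pos}
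For every $\nu\in\cG(\lambda)$ and every local $O$ we have $\langle O^*O\rangle\ge0$.
\end{lem}
\begin{proof}
Let $O':=O^*O$. For small $y>0$ we have $\|1-yO'\|\le1$ and $1-y\widehat{O'}>0$. In a square $\Lambda$ of side $\ell$, insert translates of $1-yO'$ into $T^{h+1}(\varnothing,\varnothing)$, on $k$ disjoint intervals of the even rows, with $k$ of order $\ell^2$. The result is $Z_\Lambda$ times the $\mu_\Lambda$-expectation of the product of the corresponding translates of $1-y\widehat{O'}$. By~\eqref{eq:norm}, this expectation is at most $e^{C\ell}$. Lemma~\ref{lem:bc} and Jensen's inequality give $k\,\nu(\log(1-y\widehat{O'}))\le C\ell$. Let $\ell\to\infty$ and then $y\to0$.
\end{proof}

\begin{prop}[No infinite interface]\label{prop:noinf}
No $\nu\in\cG(\lambda)$ has an infinite interface with positive probability. Consequently, the probability that a given dual edge lies on an interface of diameter at least $D$ tends to $0$ as $D\to\infty$, uniformly in $\lambda\in I$ and $\nu\in\cG(\lambda)$.
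\end{prop}
\begin{proof}
The second statement follows from the first by compactness. By the Burton--Keane argument~\cite{BK89}, an infinite cluster of a translation-invariant process has at most two ends, and it is unique if sites can always be inserted. A site can always be emptied, so there is at most one infinite empty cluster $\mathcal C$. Three infinite occupied clusters would be separated, outside a large box, by three ends of $\mathcal C$. So there are at most two infinite occupied clusters.

Fix two colors $i\ne j$ and identify row $0$ with $\Z$. Let $f_n$ and $g$ be the averages of $\one_{\{\sigma(x)=i\}}-\one_{\{\sigma(x)=j\}}$ over $0<x<n$ and over $N<x<2N$, where $N>n$. Let $U$ be the local operator that vanishes unless sites $0$ and $n$ are empty, and then exchanges the colors $i$ and $j$ between them. It is symmetric, satisfies $U^2\le1$, commutes with $g$ and anticommutes with $f_n$. By Lemma~\ref{lem:pos}, the form $(O,O'):=\frac12\langle O^*O'+O'^*O\rangle$ is positive semidefinite. Since $(U,gf_n)=0$, the Cauchy--Schwarz inequality gives
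\begin{equation}\label{eq:twist}
\nu(\widehat Ug^2)=(U,g^2)=\big(U,g(g-f_n)\big)\le\|g-f_n\|_{L^2(\nu)}.
\end{equation}

Let $B$ be a box that contains $[0,n]$ in its interior and does not meet the support of $g$. Given the configuration outside $B$, the mean of $\widehat U$ is a ratio of partition functions in $B$. Its numerator counts \textit{twisted} configurations, in which the rows above and below see two versions of the segment $(0,n)$ that differ by the exchange of $i$ and $j$. Suppose that in an ordinary configuration an empty path joins $0$ to $n$ in $B$. Choose such a path as a function of $\eta$, close it by the segment, and exchange $i$ and $j$ wherever the winding number is odd. This is a weight-preserving injection into the twisted configurations. Hence the left side of~\eqref{eq:twist} is at least the expectation of $g^2$ on the event that such a path exists.

By the ergodic theorem, $f_n$ and $g$ converge in $L^2$ to the same limit. Since finite clusters are colored independently and uniformly, this limit is $\theta_i-\theta_j$, where $\theta_i$ is the density along row $0$ of the infinite clusters of color $i$. Letting $N\to\infty$ and then $B\uparrow\Z^2$, we obtain
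\[
\nu\big((\theta_i-\theta_j)^2\,\one_{\{0\in\mathcal C\}}\one_{\{n\in\mathcal C\}}\big)\le\|\theta_i-\theta_j-f_n\|_{L^2(\nu)}\xrightarrow[n\to\infty]{}0 .
\]
Almost surely, a stationary subset of $\Z$ is empty or has positive density. Averaging over $n$ therefore shows that $\theta_1=\dots=\theta_M$ almost surely on $\{0\in\mathcal C\}$.

If an infinite interface exists with positive probability, then after rotating $\nu$ we may assume that, with positive probability, $0\in\mathcal C$ while the site $1$ lies in an infinite occupied cluster. On this event some $\theta_i$ is positive, and hence all of them are. This gives $M>2$ infinite occupied clusters, a contradiction.
\end{proof}

\begin{lem}[Averages under conditioning]\label{lem:cells}
Let $f$ be a local function with values in $[0,1]$ such that $\nu(f)<\delta$ for all $\lambda\in I$ and $\nu\in\cG(\lambda)$. The following holds for all large $\ell_0$. Let $\bar f_1,\bar f_2,\dots$ be the averages of the translates of $f$ over disjoint $\ell_0\times\ell_0$ cells in a rectangle $\Lambda$, and let $y_1,y_2,\ldots\in[0,1]$. If $\mu_\Lambda(F)=e^{-H}$, then
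\[
\mu_\Lambda\Big(\sum_ky_k\bar f_k\ \Big|\ F\Big)\le H+3\delta\sum_ky_k .
\]
\end{lem}
\begin{proof}
Obtain $\bar f_k'$ from $\bar f_k$ by dropping the translates that are not supported in the interior of the cell. For large $\ell_0$ we have $\bar f_k\le\bar f'_k+\delta$. Also, the mean of $\bar f'_k$ is at most $\delta$ under every boundary condition for that interior. Otherwise, averaging over translations and taking a limit would produce an element of some $\cG(\lambda)$, $\lambda\in I$, with $\nu(f)\ge\delta$. Given the sites outside the interiors, the $\bar f'_k$ are independent. Since $e^u\le1+2u$ on $[0,1]$, we get $\mu_\Lambda(\exp\sum y_k\bar f_k)\le\exp(3\delta\sum y_k)$. Now apply Jensen's inequality under $\mu_\Lambda(\,\cdot\mid F)$.
\end{proof}

\section{Tree labels and the transfer matrix}
\label{sec5}
This section has two parts. We first attach labels in a tree to the clusters. We then bound the fluctuations of nonlinear averages of these labels, see Proposition~\ref{prop:window}.

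\subsection*{Flows and labels}
Let $d_1:=M-2$ and $d_2:=2$, and identify the colors with the disjoint union of two \textit{classes}, $\Z_{d_1}$ and $\Z_{d_2}$. Let $G=G_1*G_2$ be the free product of the cyclic groups $G_i=\langle a_i\rangle$ of order $d_i$, with identity $e$. Let $\TT$ be the tree whose vertices are the elements $g\in G$ and the cosets $gG_i$, with an edge of conductance $d_i$ between $g$ and $gG_i$. The group acts on $\TT$ from the left. The associated random walk moves from $g$ to $gG_i$ with probability $d_i/M$, and from a coset to a uniformly chosen element of it.

The vertex $G_2$ divides $\TT$ into two isomorphic halves. Let $C_k$ be the total conductance of the edges of one half between distances $k$ and $k+1$ from $G_2$. Then $C_k\ge(d_1-1)^{\lfloor k/4\rfloor}$, so $\sum_k1/C_k<\infty$. This is the point at which $M\ge5$ is needed. For a vertex $v$ at distance $n$ from $G_2$ put
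\[
\varphi(v):=\pm\sum_{k<n}C_k^{-1}\Big/\sum_{k\ge0}C_k^{-1},
\]
with the plus sign on the half that contains $a_2$. By spherical symmetry $\varphi$ is harmonic, and so is $\varphi(g\,\cdot)$ for every $g\in G$. The closure $\Sigma$ of its range is a countable subset of $[-1,1]$. The vertices $G_1,e,G_2,a_2,a_2G_1$ have signed distances $-2,\dots,2$ from $G_2$, and multiplication by $a_2a_1^{\pm1}$ raises each of these by $4$. So there is $c_*>0$ such that
\begin{equation}\label{eq:cstar}
\varphi(a_2a_1^{\pm1}v)-\varphi(v)\ge c_*\qquad\text{for }v\in\{G_1,e,G_2,a_2,a_2G_1\}.
\end{equation}

Call an edge of $\Lambda$ \textit{open} if both its ends are occupied. Fix a set of sites, called \textit{sources}, each with a class $i$ and a charge in $\Z_{d_i}$. A \textit{flow configuration} $\omega$ consists of an occupation $\eta$, a class $i(K)$ for each occupied cluster $K$, and an antisymmetric $\Z_{d_{i(K)}}$-valued flow on the open edges of $K$. Each source must be occupied and have its prescribed class. The divergence of the flow must equal the charge at each source and vanish elsewhere. The weight is
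\[
\wt(\omega):=\lambda^{|\eta|}\prod_Kd_{i(K)}^{\,\#\text{sites}(K)-\#\text{edges}(K)}.
\]

For a dual path $\mathfrak p$ that starts outside $\Lambda$, let $\pi(\mathfrak p)\in G$ be the ordered product of the elements $a_i^k$ over the open edges that it crosses. Here $i$ is the class of the edge and $k$ is its flow from the right to the left of $\mathfrak p$. If $\mathfrak p$ ends in a face with corner $z$, the \textit{label} of $z$ along $\mathfrak p$ is $\pi(\mathfrak p)$ when $z$ is empty, and $\pi(\mathfrak p)G_i$ when $z$ is occupied and of class $i$. All open edges at a site have the same class, so $\pi(\mathfrak p)$ does not change when $\mathfrak p$ is moved across a site that is not a source.

The clusters form a \textit{nesting tree}. Its root is the empty cluster that contains the outside of $\Lambda$, and the parent of any other cluster lies across its outer interface.

\begin{lem}[Labels without sources]\label{lem:walk}
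Suppose that there are no sources. Then the total weight of the flow configurations with occupation $\eta$ is $Z_\Lambda\mu_\Lambda(\eta)$. Labels do not depend on the path and are constant on clusters. Given $\eta$, the root has label $e$, and the labels of the children of a cluster are obtained from its label by independent steps of the random walk on $\TT$.
\end{lem}
\begin{proof}
A cluster of class $i$ carries $d_i^{\,\#\text{edges}-\#\text{sites}+1}$ divergence-free flows, so it contributes $d_i$, and $d_1+d_2=M$. Given $\eta$, the classes are thus independent with probabilities $d_i/M$. A child of class $i$ of an empty cluster with label $g$ has label $gG_i$. A uniform divergence-free flow on a connected planar graph is the gradient of independent uniform heights on its bounded faces. Different children of an occupied cluster lie in different bounded faces of it, so their labels are independent and uniform in its coset.
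\end{proof}

Flows arise from the transfer matrix by a change of basis. Fix the occupied sites of a row, and give each maximal occupied interval a class $i$ and a charge $k\in\Z_{d_i}$. To these data we associate the function, supported on rows with that occupation, equal to the product over the intervals of
\[
d_i^{-1/2}\,\one_{\{\text{the color }j\text{ of the interval is in class }i\}}\,e^{2\pi\sqrt{-1}\,kj/d_i}.
\]
These functions form an orthonormal \textit{Fourier basis}. A basis vector assigns a label $X(x)$ to each site of the row. It is the product of the $a_i^k$ over the intervals entirely to the left of $x$, multiplied by $G_i$ if $x$ lies in an interval of class $i$.

Expand the constraint on each open vertical edge in characters of $\Z_{d_i}$. An entry of $T$ in the Fourier basis then becomes a sum over the flows on the open vertical edges whose total over each interval of the two rows is the charge of that interval. Each term has a factor $\lambda^{1/2}$ per particle, $d_i^{1/2}$ per interval and $d_i^{-1}$ per open vertical edge. Let $V_t$ be multiplication by the product, over the sources in row $t$, of the indicator of the prescribed class and the character of the prescribed charge. Then $\|V_t\|\le1$, and $V_t$ adds the charge of each source to that of its interval. The horizontal flow inside an interval is determined by the vertical flows and the sources. Therefore
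\begin{equation}\label{eq:flow}
(TV_hT\cdots TV_1T)(\varnothing,\varnothing)=\sum_\omega\wt(\omega).
\end{equation}
In this expansion, the basis vector on which $V_t$ acts records the flows that enter row $t$ from below. Its labels are the \textit{row labels} of $\omega$, meaning the labels along the dual path that comes from the left just below row $t$.

\subsection*{Fluctuations of local averages}
The next lemma says that one can test whether a vertical edge is open by acting on only one of its two rows.

\begin{lem}[Testing an edge]\label{lem:Pi}
There is an operator $\Pi_x$, local on $[x-2,x+2]$ and with $\|\Pi_x\|\le C$, such that
\[
(\Pi_xT)(\xi,\xi')=\one_{\{\xi(x)\ne0,\ \xi'(x)\ne0\}}\,T(\xi,\xi').
\]
For $|z-x|\ge2$, it commutes with all functions of $\xi(z)$ and with all functions of the label $X(z)$.
\end{lem}
\begin{proof}
For a function $f$ of the row, let $(\mathsf D_zf)(\xi)$ be the value of $f$ at $\xi$ with the site $z$ emptied. If $x$ is occupied and its two neighbors are empty, let $(\mathsf J_xf)(\xi)$ be the sum of $f$ over the $M$ colors at $x$, and let it be $0$ otherwise. Put
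\[
\Pi'_x:=\one_{\{\xi(x)\ne0\}}\,\mathsf D_{x-1}\mathsf D_{x+1}\Big(1-\frac{\mathsf J_x-\mathsf D_x}{M-1}\Big),\qquad \Pi_x:=\lambda^{|\xi|/2}\,\Pi_x'\,\lambda^{-|\xi|/2}.
\]
Apply $\Pi'_x$ to $\prod_zW(\xi(z),\xi'(z))$, at a row with $\xi(x)=i\ne0$. The factors at $x\pm1$ are removed, and the factor at $x$ becomes
\[
W(i,\xi'(x))-\frac{\sum_{j=1}^MW(j,\xi'(x))-1}{M-1}=\one_{\{\xi'(x)=i\}}.
\]
When $\xi(x)=\xi'(x)=i$, the removed factors equal $1$ anyway. This proves the identity. The norm is bounded because each row and column of $\Pi_x$ has boundedly many nonzero entries, of bounded size.

It remains to consider the labels. In the Fourier basis, $\mathsf D_z$ annihilates the vectors in which $z$ is occupied. If $z$ is empty, it returns the same vector plus multiples of vectors in which $z$ has been filled. Filling creates a singleton of charge $0$, or extends an interval and keeps its charge, or joins two intervals of the same class and adds their charges. None of these moves changes the label of another site. Likewise, $\mathsf J_x$ only resamples the class of a singleton of charge $0$.
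\end{proof}

A \textit{window} $w$ consists of $R$ sites in one row, spaced $5$ apart, together with an element $g_w\in G$. For $x\in w$, let $n_x^+$ and $n_x^-$ indicate that the edges going up and down from $x$ are open, and let $X(x)$ be the row label. Define $m^\pm=(m_0^\pm,m_1^\pm)$ by
\[
m_0^\pm:=\frac1R\sum_{x\in w}n_x^\pm,\qquad m_1^\pm:=\frac1R\sum_{x\in w}n_x^\pm\,\varphi(g_wX(x)).
\]
These vectors lie in the triangle $\Delta:=\{|m_1|\le m_0\le1\}$. For a real polynomial $P$ in two variables and $\varepsilon>0$, put
\[
F_w^\pm:=P(m^\pm),\qquad \cE_w:=\varepsilon+|\nabla P(m^+)|\,|\nabla P(m^-)|,
\]
where gradients are measured in the Euclidean norm.

\begin{prop}[Window estimate]\label{prop:window}
There is a constant $C_1$, depending only on $M$ and $I$, with the following property. For every $P$ and $\varepsilon$ there is $R_0$, and for every $R\ge R_0$ there is $\alpha_0>0$, such that
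\begin{equation}\label{eq:window}
\sum_\omega\wt(\omega)\exp\sum_w\Big(\alpha_w(F^+_w-F^-_w)-\frac{C_1}{R}\alpha_w^2\cE_w\Big)\le e^{C\ell}Z_\Lambda .
\end{equation}
Here $\Lambda$ is any rectangle with sides at most $\ell$, the sources are arbitrary, and $|\alpha_w|\le\alpha_0$. The windows lie on rows of the same parity, at distance at least $3$ from the sources and from the boundary, and windows on the same row are at distance at least $5$.
\end{prop}
\begin{proof}
\textit{Step 1: reduction to one window.} Let $u$ be a real function of $(n_x^+,n_x^-,X(x))_{x\in w}$. Expand it as
\[
u=\sum_{B,B'\subset w}u_{B,B'}(X)\prod_{x\in B}n^+_x\prod_{x\in B'}n_x^-,\qquad\text{and put}\qquad
\Op(u):=\sum_{B,B'\subset w}\Pi_B^*\,u_{B,B'}(X)\,\Pi_{B'},
\]
where $\Pi_B:=\prod_{x\in B}\Pi_x$. Then $\|\Op(u)\|\le C^R\sup|u|$. By Lemma~\ref{lem:Pi}, the operators attached to different sites of the windows commute, and $V_t$ commutes with $\Pi_B^*$. Hence, for a window in row $t$, replacing $V_t$ by $V_t\Op(u)$ in~\eqref{eq:flow} multiplies $\wt(\omega)$ by $u$. This can be done for all windows at once, since rows of the same parity use different factors $T$. In view of~\eqref{eq:norm}, it suffices to prove that $\|U\|\le1$ for
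\[
U:=\Op\Big(\exp\Big[\alpha(F^+-F^-)-\frac{C_1}R\alpha^2\big(\varepsilon+\nabla P(m^+)\cdot\nabla P(m^-)\big)\Big]\Big),\qquad|\alpha|\le\alpha_0 .
\]

\textit{Step 2: expansion in $\alpha$.} For a function $f$ of $(n_x,X(x))_{x\in w}$ write $A_f:=\Op(f(n^-,X))$. Then
\[
\Op\big(f(n^+,X)f'(n^-,X)\big)=A_f^*A_{f'}.
\]
Let $A$, $A'$ and $\Gamma_p$ be the operators $A_f$ for $f=P(m)$, $P(m)^2$ and $\partial_pP(m)$, where $p=0,1$, and let $\Gamma:=\Gamma_0^*\Gamma_0+\Gamma_1^*\Gamma_1$. Taylor's formula gives
\[
U=1+\alpha(A^*-A)+\alpha^2\Big(\frac{A'+A'^*}2-A^*A-\frac{C_1}R(\varepsilon+\Gamma)\Big)+O(|\alpha|^3).
\]
The first-order term is antisymmetric, and so
\begin{equation}\label{eq:UU}
U^*U=1+\alpha^2\Big(\Xi-\frac{2C_1}R(\varepsilon+\Gamma)\Big)+O(|\alpha|^3),\qquad
\Xi:=[A,A^*]+(A'-A^2)+(A'-A^2)^* .
\end{equation}
The error terms depend on $P$, $\varepsilon$ and $R$, but not on $\Lambda$ or $g_w$.

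\textit{Step 3: expansion in $1/R$.} In this step the error terms depend on $P$ but not on $R$. Let $\psi_0:=1$ and $\psi_1:=\varphi(g_w\,\cdot)$, and define the single-site operators
\[
S_{p,x}:=\psi_p(X(x))\Pi_x,\qquad b_{pq,x}:=(\psi_p\psi_q)(X(x))\Pi_x-S_{p,x}S_{q,x},\qquad b'_{pq,x}:=[S_{p,x},S_{q,x}^*].
\]
Their norms are at most $C$. Denote their averages over $x\in w$ by a bar. Any two such averages, or their adjoints, commute up to $O(1/R)$.

A monomial $m_{p_1}\cdots m_{p_k}$ is the average over $\mathbf x\in w^k$ of $f_{\mathbf x}:=\prod_in_{x_i}\psi_{p_i}(X(x_i))$. When the $x_i$ are distinct, $A_{f_{\mathbf x}}=\prod_iS_{p_i,x_i}$. In particular, $\Gamma_p=\partial_pP(\bar S_0,\bar S_1)+O(1/R)$, for any ordering of the factors. Take a second monomial $m_{q_1}\cdots m_{q_l}$, with terms $f'_{\mathbf y}$, and consider
\[
A_{f_{\mathbf x}f'_{\mathbf y}}-A_{f_{\mathbf x}}A_{f'_{\mathbf y}}\qquad\text{and}\qquad[A_{f_{\mathbf x}},A^*_{f'_{\mathbf y}}].
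\]
Both vanish unless $\mathbf x$ and $\mathbf y$ share a site. The pairs $(\mathbf x,\mathbf y)$ with more than one coincidence among their entries form a fraction $O(R^{-2})$ of all pairs. For each $(i,j)$, those whose only coincidence is $x_i=y_j$ form a fraction $1/R+O(R^{-2})$. For such a pair, the two expressions equal $b_{p_iq_j,x_i}$ and $b'_{p_iq_j,x_i}$, multiplied by the remaining single-site factors. Summing over $i$ and $j$ differentiates the two monomials. Therefore
\[
A'-A^2=\frac1R\sum_{p,q}\Gamma_p\,\bar b_{pq}\,\Gamma_q+O(R^{-2}),\qquad
[A,A^*]=\frac1R\sum_{p,q}\Gamma_q^*\,\bar b'_{pq}\,\Gamma_p+O(R^{-2}).
\]
Since $\Gamma_p\Gamma_p^*=\Gamma_p^*\Gamma_p+O(1/R)$, the Cauchy--Schwarz inequality gives
\[
\Xi\le\frac{C_1}R\,\Gamma+O(R^{-2}),
\]
where $C_1$ depends only on the bounds for $b$ and $b'$. For $R\ge R_0$, the coefficient of $\alpha^2$ in~\eqref{eq:UU} is then at most $-C_1\varepsilon/R$. Hence $U^*U\le1$ for small $|\alpha|$.
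\end{proof}

By rotation, Proposition~\ref{prop:window} also holds for windows in columns, with labels computed along columns.

\section{Proof of the bound for pinned crossings}
\label{sec6}
We prove Proposition~\ref{prop:pinned} by contradiction, in three stages. We first turn the repeated crossings into an array of vortices. We then choose windows whose averages can be rounded, see Lemma~\ref{lem:good}. Finally we apply the window estimate around each vortex.

Let $E=E(x,y,y')$ and suppose that $\zeta(E)>r^{-13}$. Then there are arbitrarily large $N\in4\Z$ for which, in $\Lambda:=[0,Nr]\times[0,3Nr]$,
\begin{equation}\label{eq:H}
H:=-\log\mu_\Lambda(E^N)\le13N^2\log r .
\end{equation}

\subsection*{Construction of the vortices}
On $E^N$, the arcs in each horizontal row of blocks join into one arc that crosses $\Lambda$. For $t\in12r\Z\cap(0,3Nr)$, let $K_t^1$ and $K_t^2$ be the occupied clusters along the arcs just above and just below row $t$. If there are several possible arcs, we fix them by any rule. No open edge crosses an interface, so all these clusters are distinct. Each of them reaches the left side of $\Lambda$ and is thus a child of the root.

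For each such $t$ and each $u\in4r\Z\cap(0,Nr)$, call $(u+x,t)$ a \textit{center}. Following the arcs, choose a path in $K^1_t$ from $(u+x,t+1)$ to $(u+2r-x,t+1)$ inside $[u,u+2r]\times[t+1,t+3r]$. Choose likewise a path in $K^2_t$ from $(u+x,t-1)$ to $(u+2r-x,t-1)$ inside $[u,u+2r]\times[t-3r,t-1]$. These \textit{added paths} depend on $\eta$, but their endpoints do not. The straight segment that joins the ends of an added path is its \textit{cut}, and has length at least $r$.

Define a law $Q$ on flow configurations as follows. Sample $\eta$ from $\mu_\Lambda(\,\cdot\mid E^N)$. Give class $i$ to each $K^i_t$, and sample the remaining classes and a divergence-free flow as in Lemma~\ref{lem:walk}. Let $X^0$ and $\pi^0$ be the resulting labels of the sites and products at the faces. Finally, add a unit flow along each added path. The sources are now the endpoints of the added paths, with deterministic classes and charges. On its support, $Q(\omega)=\wt(\omega)/Z_Q$, where
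\begin{equation}\label{eq:ZQ}
Z_Q=Z_\Lambda\,e^{-H}\,(d_1d_2/M^2)^{N/4-1}.
\end{equation}
We write $\E$ for expectation under $Q$.

\begin{lem}[Labels with vortices]\label{lem:vortex}
Under $Q$, every dual path $\mathfrak p$ from outside $\Lambda$ to a face $\mathsf f$ satisfies
\[
\pi(\mathfrak p)=\gamma(\mathfrak p)\,\rho(\mathsf f)\,\pi^0(\mathsf f).
\]
Here $\gamma(\mathfrak p)$ is deterministic: it is the ordered product of one factor $a_i^{\pm1}$ for each crossing of a cut of class $i$. The element $\rho(\mathsf f)$ depends only on $\eta$. It belongs to $G_i$ if $\mathsf f$ lies in the rectangle assigned above to an added path of class $i$, and it equals $e$ otherwise.
\end{lem}
\begin{proof}
Close each added path by returning along its cut. In its rectangle put $\rho(\mathsf f):=a_i^{\iota(\mathsf f)}$, where $\iota$ is the winding number of the closed curve. Consider a step from $\mathsf f$ to $\mathsf f'$ across an edge. Let $j$ and $j'$ be the net numbers of times that the added path and the cut traverse this edge from the right to the left of the step. We choose the sign of $\iota$ so that $\iota(\mathsf f')-\iota(\mathsf f)=j+j'$.

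If $j\ne0$, the edge belongs to $K^i_t$, whose label $X^0$ is $G_i$. In that case $\pi^0(\mathsf f')$ lies in $G_i$ and commutes with $a_i$. Hence in all cases the step changes $\gamma\rho(\mathsf f)\pi^0(\mathsf f)$ into
\[
\gamma\,\rho(\mathsf f)\,a_i^{j}\,\pi^0(\mathsf f')=\gamma\,a_i^{-j'}\,\rho(\mathsf f')\,\pi^0(\mathsf f').
\]
The lemma follows by induction along $\mathfrak p$.
\end{proof}

For each center and each $s=5\cdot2^k\in[\sqrt r,r/5]$, consider the \textit{annulus} $[-2s,2s)^2\setminus[-s,s)^2$, in coordinates relative to the center. The annuli are disjoint, lie in $\Lambda$, and are far from the sources. Their number $\cN$ is at least $cN^2\log r$, so by~\eqref{eq:H}
\begin{equation}\label{eq:HN}
H\le C_2\,\cN
\end{equation}
for an absolute constant $C_2$.

Let $\sq_0,\sq_1,\sq_2,\sq_3$ be the four $s\times s$ corner squares of an annulus, counterclockwise from the lower left, and let $\sq_4:=\sq_0$. For $k=1,\dots,4$, let $\rc_k$ be the rectangle spanned by $\sq_{k-1}$ and $\sq_k$. Define labels $X_k$ on $\rc_k$ along dual paths that come horizontally from the left to $\sq_0$ and then run through $\rc_1,\dots,\rc_k$. Only $\rc_2$ is crossed by cuts, and the paths meet first the one of class $2$ and then the one of class $1$. Lemma~\ref{lem:vortex} has the following consequences.
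\begin{itemize}
\item[(L1)] $X_k(z)=g_k(z)X^0(z)$, where $g_k(z)\in G$ depends only on $\eta$. The element $g_k(z)$ is constant along any segment that stays at distance at least $2$ from the added paths.
\item[(L2)] $X_k=X_{k+1}$ and $g_k=g_{k+1}$ on $\sq_k$ for $k=1,2,3$. On $\sq_0$ we have $g_1\in G_2$ and $g_4=a_2a_1^{\pm1}g_1$.
\item[(L3)] On any horizontal segment of $\rc_k$, the labels $X_k$ are the row labels multiplied on the left by a deterministic element of $G$. The same holds for vertical segments and column labels.
\end{itemize}

For $0\le D\le r$, call a cluster \textit{$D$-large} if it is the root or its outer interface has diameter at least $D$. For $z\in\rc_k$, let $X^0_D(z)$ be the label $X^0$ of the innermost $D$-large cluster among the cluster of $z$ and its ancestors, and put
\[
Y^k_D(z):=\varphi\big(g_k(z)X^0_D(z)\big)\in\Sigma .
\]
Thus $Y_0^k=\varphi(X_k)$. The clusters $K^i_t$ are $r$-large, and every other step of the nesting tree is a step of the random walk. Since $\varphi$ is harmonic, given $\eta$ the process $Y^k_D(z)$ is a martingale as $D$ decreases. Its conditional mean is $\varphi(g_k(z)v)$, where $v=G_i$ if the cluster of $z$ is some $K^i_t$ or descends from it, and $v=e$ otherwise.

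Denote averages over a square by a bar. By (L2), the following sum telescopes to $\E[\bar Y_D^4(\sq_0)-\bar Y_D^1(\sq_0)]$, and~\eqref{eq:cstar} gives
\begin{equation}\label{eq:winding}
\sum_{k=1}^4\E\big[\bar Y^k_D(\sq_k)-\bar Y^k_D(\sq_{k-1})\big]\ge c_* .
\end{equation}

\subsection*{Choice of the windows}
Let $R$ be a power of $2$. When $r$ is large compared with $R$, every scale $s$ is a multiple of $5R$. Divide the rows of $\rc_2$ and $\rc_4$, and the columns of $\rc_1$ and $\rc_3$, into \textit{spans} of $5R$ consecutive sites. Every fifth site of a span, starting from the first, forms a window. By (L3) we can choose $g_w$ so that $m_1^\pm$ is computed from the labels $X_k$. An annulus has $16s^2/(5R)$ windows. A \textit{random window} is obtained by choosing an annulus uniformly and then one of its windows uniformly.

Given all sites other than its ends and their neighbors, an edge is open with probability at least $2c_0$, for some constant $c_0>0$. Under a Gibbs measure, therefore, $m_0^\pm\ge c_0$ except with probability $Ce^{-cR}$. Given $D\le r$ and $\delta_1>0$, call a window in $\rc_k$ \textit{good} if
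\begin{itemize}
\item[(a)] $m_0^+\ge c_0$ and $m_0^-\ge c_0$;
\item[(b)] no interface of diameter at least $D$ comes within distance $3$ of its span;
\item[(c)] both ratios $m_1^\pm/m_0^\pm$ are within $\delta_1$ of $Y^k_D$.
\end{itemize}
The added paths run along interfaces of diameter at least $r$. So (b) and (L1) imply that $Y^k_D$ is constant on the span, which gives a meaning to (c).

\begin{lem}[Most windows are good]\label{lem:good}
For all $\delta_1,\delta_2>0$ and $R_0$, there is a finite list of pairs $(R,D)$ with $R\ge R_0$ that has the following property. If $r$ is large enough and~\eqref{eq:HN} holds, then for some pair in the list a random window is good under $Q$ with probability at least $1-\delta_2$.
\end{lem}
\begin{proof}
Let $J$ be a large integer and $D_1:=1$. We choose $R_j$ and $D_{j+1}$ successively for $j=1,\dots,J$. Let $f_j$ indicate that (a) or (b) fails, with parameters $(R_j,D_{j+1})$, for the horizontal or the vertical window starting at the origin. First take a large power of two $R_j\ge\max\{R_0,JD_j\}$, and then a large $D_{j+1}>D_j$. By the bound on $m_0^\pm$ and Proposition~\ref{prop:noinf}, we can arrange that
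\[
\nu(f_j)<\frac1{JR_j}\qquad\text{for all }\lambda\in I\text{ and }\nu\in\cG(\lambda).
\]
The list consists of the pairs $(R_j,D_{j+1})$.

Apply Lemma~\ref{lem:cells} to $f_j$, with $F=E^N$ and $\ell_0$ a power of $2$. For large $r$ the annuli are unions of cells. Give each annulus the total weight $C_2JR_j$, shared equally among its cells. Each cell then has weight at most $1$, provided $r$ is large. By~\eqref{eq:HN}, the mean of $f_j$ at a uniform site of a uniform annulus is at most $4/(JR_j)$. An annulus has $12s^2$ sites, and at most two windows start at each site. Hence, for every $j$, a random window violates (a) or (b) with probability at most $30/J$.

It remains to treat (c). We omit the index $k$. Under (b),
\[
m_1^\pm-m_0^\pm Y_{D_{j+1}}=\frac1{R_j}\sum_{z\in w}n_z^\pm\,(Y_0-Y_{D_j})(z)+\frac1{R_j}\sum_{z\in w}n_z^\pm\,(Y_{D_j}-Y_{D_{j+1}})(z).
\]
Condition on $\eta$ and on the labels of the $D_j$-large clusters. The terms of the first sum are then centered. Two of them at distance more than $D_j$ are independent, since all common ancestors of their clusters are $D_j$-large. So the first average has second moment at most $CD_j/R_j\le C/J$.

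The second average has second moment at most the mean over $z\in w$ of $\E(Y_{D_j}-Y_{D_{j+1}})^2(z)$. Martingale increments are orthogonal and $|Y_D|\le1$, so
\[
\sum_{j=1}^J\E\,(Y_{D_j}-Y_{D_{j+1}})^2(z)\le1\qquad\text{for every }z .
\]
The law of a uniform site of a random window, together with its rectangle, does not depend on $j$. Hence for some $j$ the second average, in a random window, has second moment at most $1/J$. For this $j$, Chebyshev's inequality bounds by $C/(Jc_0^2\delta_1^2)$ the probability that (a) and (b) hold but (c) fails. It suffices to take $J$ large.
\end{proof}

\subsection*{Conclusion}
\begin{proof}[Proof of Proposition~\ref{prop:pinned}]
We first fix the parameters, none of which depends on $r$ or $N$. Let $\delta:=c_*/100$. The set $\Sigma$ is compact and has Lebesgue measure zero. So there are a smooth function $\Phi$ and $0<\delta_1\le\delta$ such that $|\Phi(u)-u|\le\delta$ for all $u$, and $\Phi'=0$ within distance $\delta_1$ of $\Sigma$. Choose $\kappa\ge1$ with
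\begin{equation}\label{eq:kappa}
\kappa c_*/2>240\,C_1+4C_2+1,
\end{equation}
and put $\varepsilon:=\kappa^{-2}$. Choose a polynomial $P$ such that, on $\Delta\cap\{m_0\ge c_0\}$,
\[
|P-\Phi(m_1/m_0)|\le\delta\qquad\text{and}\qquad\big|\nabla P-\nabla[\Phi(m_1/m_0)]\big|^2\le\varepsilon .
\]
Choose $\delta_2>0$ with $16\,\delta_2\sup_\Delta(1+|P|+|\nabla P|^2)\le\min\{\delta,\varepsilon\}$. Take $R_0$ from Proposition~\ref{prop:window}, and then the list from Lemma~\ref{lem:good}.

Now let $r$ be large, let $N$ satisfy~\eqref{eq:H}, and let $(R,D)$ be the pair given by Lemma~\ref{lem:good}. In a good window, $m_1^\pm/m_0^\pm$ lies within $\delta_1$ of $Y^k_D\in\Sigma$. Hence
\begin{equation}\label{eq:good}
|F_w^\pm-Y^k_D|\le3\delta\qquad\text{and}\qquad\cE_w\le2\varepsilon .
\end{equation}
By the choice of $\delta_2$, the mean of $\cE_w$ in a random window is at most $3\varepsilon$.

For each annulus, let $\bar F_k(\sq)$ be the average of $F^-_w$ over the windows of $\rc_k$ that lie in the square $\sq$, and put
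\[
\Theta:=\sum_{k=1}^4\big[\bar F_k(\sq_k)-\bar F_k(\sq_{k-1})\big].
\]
Each of these eight averages involves one sixteenth of the windows. By~\eqref{eq:good} and the choice of $\delta_2$, each differs from the corresponding $\bar Y^k_D$ by at most $4\delta$, in expectation and on average over the annuli. So~\eqref{eq:winding} gives
\begin{equation}\label{eq:lower}
\sum_{\text{annuli}}\E\,\Theta\ge(c_*-32\delta)\,\cN\ge\frac{c_*}2\,\cN .
\end{equation}

Let $w'$ be the window next to $w$ on its $+$ side, in the same rectangle. Then $F^+_w=F^-_{w'}$, because both are computed from the same open edges, and the two ends of an open edge have the same label $X_k$. The two corner squares of a rectangle differ by a translation of $3s$ steps. Telescoping along this translation, and then averaging over the $s\cdot s/(5R)$ windows of a square, we obtain
\[
\Theta=\sum_w\beta_w(F^+_w-F^-_w)\qquad\text{with deterministic }|\beta_w|\le 5R/s .
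\]
Since an annulus has $16s^2/(5R)$ windows, summing over all annuli yields
\begin{equation}\label{eq:energy}
\frac1R\sum_w\beta_w^2\,\E\,\cE_w\le80\cdot3\varepsilon\,\cN .
\end{equation}

Put $\alpha_w:=\kappa\beta_w$. Then $|\alpha_w|\le5\kappa R/\sqrt r\le\alpha_0$ for large $r$, because $R$ ranges over a finite list. Split the windows into four families, according to their direction and to the parity of their row or column. For each family, Jensen's inequality under $Q$, together with~\eqref{eq:window} and~\eqref{eq:ZQ}, gives
\[
\E\sum_w\Big(\alpha_w(F^+_w-F^-_w)-\frac{C_1}R\alpha_w^2\cE_w\Big)\le\log\frac{e^{CNr}Z_\Lambda}{Z_Q}\le H+CNr .
\]
We add the four inequalities and use~\eqref{eq:HN}, \eqref{eq:lower}, \eqref{eq:energy} and $\kappa^2\varepsilon=1$. The result is
\[
\big(\kappa c_*/2-240\,C_1\big)\,\cN\le4C_2\,\cN+CNr .
\]
Since $\cN\ge cN^2$ and $N$ can be taken arbitrarily large, this contradicts~\eqref{eq:kappa}.
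\end{proof}

\end{document}
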